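\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{co}[thm]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}

\title[Compactness of operators on Bergman spaces]{Compactness of operators on the Bergman space of a weakly pseudoconvex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that on every bounded convex domain, every Thullen domain, and every pseudoconvex domain of finite type in $\C^2$, an operator on the Bergman space is compact if and only if it lies in the Toeplitz algebra and its Berezin transform vanishes at the boundary. Among domains with bounded intrinsic geometry, this characterization holds exactly when the Bergman distance has property~A. We also show that the Axler--Zheng theorem is false for general smooth bounded pseudoconvex domains. It fails in $\C^2$ for polynomial symbols, on a domain of finite type in $\C^3$, and in $\C^3$ for a single positive Toeplitz operator.

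\medskip
\noindent{\bf AMS Classification Numbers}: 32A25, 32A36, 32T25, 47B35, 51F30
\end{abstract}
\maketitle

\section{Introduction}

For a domain $\Omega\subset\C^n$ with Lebesgue measure $\sigma$, write $A^2(\Omega)$ for the space of holomorphic functions in $L^2(\Omega)$ and $P$ for the orthogonal projection onto it. Let $K(w,z)=K_z(w)$ be the Bergman kernel and put $k_z=K_z/\|K_z\|$. A symbol $u\in L^\infty(\Omega)$ defines the Toeplitz operator $T_uf=P(uf)$ on $A^2(\Omega)$. The norm closed algebra generated by these operators is the Toeplitz algebra $\T$. The Berezin transform of a bounded operator $T$ is $\widetilde T(z)=\langle Tk_z,k_z\rangle$. The notation $z\to\partial\Omega$ means that $z$ leaves every compact subset of $\Omega$.

Axler and Zheng \cite{AZ} proved that a finite sum of finite products of Toeplitz operators on the disc is compact if and only if its Berezin transform vanishes at the boundary. Su\'arez \cite{Su} obtained a complete description of the compact operators on the ball:
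\begin{equation}\label{S}
T\text{ is compact}\iff T\in\T\ \text{ and }\ \widetilde T(z)\to0\text{ as }z\to\partial\Omega .
\end{equation}
These results were extended to bounded symmetric domains by Engli\v s \cite{En} and Hagger \cite{Ha}, and to smooth strongly pseudoconvex domains by Wang and Xia \cite{WX}. On more general domains the known results restrict the symbols. \v Cu\v ckovi\'c and \c Sahuto\u glu \cite{CS} treat symbols continuous on $\overline\Omega$ when the $\db$-Neumann operator is compact. Chen, Ouyang and Tang \cite{COT} treat positive symbols on domains with bounded intrinsic geometry. Whether the Axler--Zheng theorem holds on all smooth bounded pseudoconvex domains has been an open question; see \cite{DS}. The recent counterexamples of Looi \cite{Lo} and of Li and Wang \cite{LW} concern unbounded symbols on the ball and weighted spaces on the disc, respectively.

Our starting point is the work of Huo and Wick \cite{HW} on the Thullen domain
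\[
U^\alpha=\{z\in\C^2:|z_1|^{2/\alpha}+|z_2|^2<1\},\qquad\alpha>0 .
\]
Their main theorem, \cite[Theorem 5.1]{HW}, assumes a condition equivalent to
\begin{equation}\label{Lp}
\sup_{z}\int_{U^\alpha}\big(|Tk_z|^p+|T^*k_z|^p\big)|k_z|^{2-p}\,d\sigma<\infty\quad\text{for some }p>4,
\end{equation}
and concludes that $T$ is compact if and only if $\|Tk_z\|\to0$. They ask whether products of Toeplitz operators can be included, whether $\|Tk_z\|$ can be replaced by $\widetilde T(z)$, and whether other domains can be treated.

This paper has a positive part and a negative part. In the positive part we prove that, if $\Omega$ has bounded intrinsic geometry in the sense of Zimmer \cite{Z1}, then
\[
\eqref{S}\text{ holds on }\Omega\iff\text{the Bergman distance of $\Omega$ has Yu's property A.}
\]
See Theorem \ref{main}. We verify property A, and hence \eqref{S}, for all bounded convex or $\C$-convex domains with no assumption on the boundary, for all Thullen domains, and for all smooth bounded pseudoconvex domains of finite type in $\C^2$. See Corollary \ref{domains}. Operators satisfying \eqref{Lp} belong to $\T$ (Theorem \ref{HWT}). So the theorem of Huo and Wick holds on the whole Toeplitz algebra, with the Berezin transform in place of $\|Tk_z\|$.

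In the negative part we answer the question recorded in \cite{DS}. We construct smooth bounded pseudoconvex domains on which the following operators are not compact, although their Berezin transforms vanish at the boundary:
\begin{enumerate}
\item $T_{\bar z_1}T_{z_1}-T_{z_1}T_{\bar z_1}$, on a Hartogs domain in $\C^2$ (Theorem \ref{exA});
\item $T_{\bar u}T_u-T_uT_{\bar u}$ with $u\in L^\infty$, on a domain of finite type in $\C^3$ (Theorem \ref{exB});
\item $T_{1_E}$ for a Borel set $E$, on a domain in $\C^3$ (Theorem \ref{exC}).
\end{enumerate}
By the first two examples, neither ``finite type'' nor ``in $\C^2$'' can be dropped from the positive result.

Localization by slowly varying partitions goes back to \cite{Su}. Axiomatic versions, in which finite asymptotic dimension or property A is assumed together with a localization hypothesis, appear in \cite{MW,BM,HS}. We obtain the localization from a $\db$-estimate, so no off-diagonal estimate of the kernel is needed. The necessity of property A rests on a theorem of Roe and Willett \cite{RW}.

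Section 2 collects facts about bounded intrinsic geometry. In Section 3 we approximate localized operators by Toeplitz operators, and in Section 4 we verify property A. The compactness theorem is proved in Section 5 and the counterexamples are built in Section 6. Section 7 lists a consequence and some remaining questions.

\section{Preliminaries}

We write $f\lesssim g$ if $f\le Cg$ for a constant $C$, and $f\simeq g$ if also $g\lesssim f$. The unit disc and unit ball are $\D$ and $\B$. Put
\[
K(z)=K(z,z),\qquad d\lambda=K(z)\,d\sigma,\qquad \hat f(z)=f(z)/\sqrt{K(z)} .
\]
Then $f\mapsto\hat f$ is an isometry of $A^2(\Omega)$ into $L^2(\lambda)$. We denote by $|v|_z$ the Bergman length of a vector $v$ at $z$, by $d$ the Bergman distance, by $B(z,R)$ its balls, and by $\|f\|_{z,R}$ the norm of $f$ in $L^2(B(z,R),\sigma)$. Lengths of one-forms are also measured in the Bergman metric. Finally, $(f\otimes g)h=\langle h,g\rangle f$.

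A domain has \emph{bounded intrinsic geometry} if it carries a complete K\"ahler metric with bounded sectional curvature and positive injectivity radius, which is comparable to the Levi form of a $C^2$ function whose gradient is bounded in this metric. The notion is biholomorphically invariant. By \cite{Z1}, the class contains the $\C$-convex domains with no complex line, the smooth bounded pseudoconvex domains of finite type in $\C^2$, and the holomorphic homogeneous regular domains. The last class contains the Thullen domains \cite[Theorem 5.1]{DGZ}.

\emph{In Sections 2--5, $\Omega$ has bounded intrinsic geometry.} We use the following facts from \cite{Z1}; see also \cite{Z2}. The third is the Donnelly--Fefferman estimate.
\begin{enumerate}
\item[(Z1)] The Bergman metric is complete and comparable to the Kobayashi metric.
\item[(Z2)] There are $C_0\ge1$ and holomorphic embeddings $\Phi_z:\B\to\Omega$ with $\Phi_z(0)=z$ such that, uniformly in $z\in\Omega$ and $\zeta\in\B$,
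\[
C_0^{-1}|v|\le|\Phi_z'(\zeta)v|_{\Phi_z(\zeta)}\le C_0|v|,\qquad K(\Phi_z(\zeta))\,|\det\Phi_z'(\zeta)|^2\simeq1 .
\]
\item[(Z3)] $\|h-Ph\|^2\lesssim\int_\Omega|\db h|^2\,d\sigma$ for $h\in L^2(\Omega)$.
\end{enumerate}

By (Z2), $B(z,t/C_0)\subset\Phi_z(t\B)\subset B(z,C_0t)$ for $0<t\le1$, and $\lambda$ is comparable to the Riemannian volume. It follows that for each $R$ the measure $\lambda(B(z,R))$ is bounded below by a positive constant and above by a constant $v(R)$. It also follows that a ball of radius $R$ is covered by a bounded number of balls of any fixed radius. The operator $U_zf=(f\circ\Phi_z)\det\Phi_z'$ satisfies $\|U_zf\|_{L^2(\B)}\le\|f\|_{z,C_0}$. Hence the mean value inequality gives
\begin{equation}\label{mean}
|\hat h(z)|\lesssim\|h\|_{z,C_0}\qquad\text{for $h$ holomorphic on }B(z,C_0).
\end{equation}
In particular $k_z\to0$ weakly as $z\to\partial\Omega$.

\begin{lem}\label{comm}
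Let $\xi=(\xi_j):\Omega\to\ell^2$ be bounded, with real locally Lipschitz coordinates satisfying $\sum_j|d\xi_j|^2\le\eps^2$ a.e. Define $V:L^2(\Omega)\to L^2(\Omega)\otimes\ell^2$ by $Vh=(\xi_jh)_j$. Then $\|(P\otimes1)V-VP\|\lesssim\eps$.
\end{lem}
\begin{proof}
The operator equals $(P\otimes1)V(I-P)-((I-P)\otimes1)VP$. For $f\in A^2(\Omega)$, (Z3) gives $\sum_j\|(I-P)(\xi_jf)\|^2\lesssim\eps^2\|f\|^2$, which bounds the second term. The adjoint of the first term sends a sequence $(f_j)$ in $A^2(\Omega)$ to $(I-P)\sum\xi_jf_j$. Since $|\db\sum\xi_jf_j|^2\lesssim\eps^2\sum|f_j|^2$, (Z3) applies again.
\end{proof}

\begin{lem}\label{tail}
For all $z\in\Omega$ and $R>0$ we have $\int_{\Omega\setminus B(z,R)}|k_z|^2\,d\sigma\lesssim R^{-2}$.
\end{lem}
\begin{proof}
We may assume $R\ge2C_0$. By \eqref{mean} and duality, $k_z=Ph$ for some $h$ supported in $B(z,C_0)$ with $\|h\|\lesssim1$. Let $\chi$ be a $(2/R)$-Lipschitz function that is $0$ on $B(z,C_0)$ and $1$ off $B(z,R)$. Then $\chi k_z=(\chi P-P\chi)h$, and Lemma \ref{comm} applies.
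\end{proof}

\section{A sufficient condition for membership in the Toeplitz algebra}

The following lemma replaces the translation operators that are available on the ball.

\begin{lem}\label{local}
For all $R,\eps>0$ there is $M$ with the following property. If $d(z,w)\le R$, then there is a symbol $u$ with $|u|\le M1_{B(z,R+C_0)}$ such that
\begin{equation}\label{loc}
\big|\langle(k_z\otimes k_w-T_u)f,g\rangle\big|\le\eps\,\|f\|_{z,R+C_0}\|g\|_{z,R+C_0},\qquad f,g\in A^2(\Omega).
\end{equation}
\end{lem}
\begin{proof}
Put $r=1/(2C_0)$ and suppose first that $R\le r$. Then $w=\Phi_z(\eta)$ with $|\eta|\le1/2$, and
\[
\langle(k_z\otimes k_w)f,g\rangle=c\,(U_zf)(\eta)\,\overline{(U_zg)(0)},\qquad|c|\simeq1 .
\]
On $A^2(\B)$, Toeplitz operators with bounded compactly supported symbols are dense in the compact operators. Indeed, a trace class operator that annihilates them has zero Berezin transform, and so is zero. The forms $(F,G)\mapsto F(\eta)\overline{G(0)}$ with $|\eta|\le1/2$ make up a norm compact set. They can therefore be approximated to any given accuracy with uniformly bounded symbols $u_0$. Take $u=c\,u_0\circ\Phi_z^{-1}$ on $\Phi_z(\B)$ and $u=0$ elsewhere.

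Assume now that the lemma holds for some $R\ge r$, and let $R<d(z,w)\le R+r/2$. Choose $w'$ on a geodesic from $z$ to $w$ with $d(z,w')=R-r/2$. Then $w=\Phi_{w'}(\eta)$ with $|\eta|\le1/2$. Evaluations at points of $\frac r{2C_0}\B$ span a dense subspace of the dual of $A^2(\B)$. By compactness in $\eta$, there are finitely many $w_i\in B(w',r/2)$ and constants $c_i$ with
\[
\Big|\hat f(w)-\sum_ic_i\hat f(w_i)\Big|\le\eps\|f\|_{w',C_0},\qquad\sum_i|c_i|\le M_1,
\]
where $M_1$ depends only on $\eps$ and $\Omega$. Since $d(z,w_i)\le R$, there are symbols $u_i$ for the pairs $(z,w_i)$ with error $\eps/M_1$. By \eqref{mean}, $u=\sum c_iu_i$ satisfies \eqref{loc} for the radius $R+r/2$ with error $C\eps$. The lemma follows by induction.
\end{proof}

\begin{prop}\label{offdiag}
Let $T$ be bounded on $A^2(\Omega)$ with $\widetilde T(z)\to0$ as $z\to\partial\Omega$. Then for each $R$,
\[
\sup\{|\langle Tk_z,k_w\rangle|:d(z,w)\le R\}\to0\qquad\text{as }z\to\partial\Omega .
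\]
\end{prop}
\begin{proof}
Take $u$ from Lemma \ref{local}, and let $J:A^2(\Omega)\to L^2(B(z,R+C_0))$ be the restriction map. Its squared Hilbert--Schmidt norm is $\lambda(B(z,R+C_0))$. By \eqref{loc}, $k_z\otimes k_w-T_u=J^*EJ$ with $\|E\|\le\eps$, so this operator has trace norm at most $\eps v(R+C_0)$. Now $\operatorname{tr}(T(k_z\otimes k_w))=\langle Tk_z,k_w\rangle$ and $\operatorname{tr}(TT_u)=\int u\widetilde T\,d\lambda$. Hence
\[
|\langle Tk_z,k_w\rangle|\le v(R+C_0)\Big(\eps\|T\|+M\sup_{B(z,R+C_0)}|\widetilde T|\Big).
\]
Let $z\to\partial\Omega$ and then $\eps\to0$.
\end{proof}

\begin{prop}\label{band}
Let $\nu$ be a complex Radon measure on $\Omega\times\Omega$, supported in $\{d(z,w)\le R\}$, with $\sup_x|\nu|(B(x,1)\times\Omega)<\infty$. Then the weak integral
\[
S_\nu=\int k_z\otimes k_w\,d\nu(z,w)
\]
is a norm limit of Toeplitz operators with bounded symbols. In particular every compact operator belongs to $\T$.
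\end{prop}
\begin{proof}
Put $R'=R+C_0+1$. A symbol that satisfies \eqref{loc} for one pair also satisfies it for all nearby pairs, with error $2\eps$ and radius $R'$. We can therefore choose the symbols $u_{z,w}$ to be constant on the pieces of a countable Borel partition. The function $u=\int u_{z,w}\,d\nu$ is bounded, because $|u(x)|\le M|\nu|(B(x,R')\times\Omega)$. By Fubini's theorem $\int\|f\|_{z,R'}^2\,d|\nu|\le C\|f\|^2$, with $C$ independent of $\eps$. The Cauchy--Schwarz inequality now gives $\|S_\nu-T_u\|\le2C\eps$. For the last statement, note that the operators $k_z\otimes k_w$ span a dense subspace of the compact operators.
\end{proof}

We turn to the hypothesis of Huo and Wick. They require that $(Tk_z\circ\psi_z)J_z$ and $(T^*k_z\circ\psi_z)J_z$ be bounded in $L^p(U^\alpha)$, uniformly in $z$. Here $\psi_z$ is a certain homeomorphism of $U^\alpha$ with real Jacobian $|J_z|^2$, and $|(k_z\circ\psi_z)J_z|\simeq1$ by the proof of \cite[Corollary 3.2]{HW}. Changing variables by $\psi_z$ shows that this requirement is equivalent to \eqref{Lp}.

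\begin{thm}\label{HWT}
Every bounded operator $T$ on $A^2(U^\alpha)$ that satisfies \eqref{Lp} belongs to $\T$.
\end{thm}
\begin{proof}
The Bergman kernel of $U^\alpha$ is (see \cite[Section 2]{HW})
\begin{equation}\label{ker}
K(w,z)=\frac{\alpha+1+(\alpha-1)y}{\pi^2(1-w_2\bar z_2)^{2+\alpha}(1-y)^3},\qquad y=\frac{w_1\bar z_1}{(1-w_2\bar z_2)^\alpha},
\end{equation}
and the numerator has modulus $\simeq1$. We first show that if $0<b<1/3$ and $\delta=a+b-1>0$, then
\begin{equation}\label{FR}
\int_{U^\alpha}|K(w,z)|^aK(w)^b\,d\sigma(w)\lesssim K(z)^\delta .
\end{equation}
Write $w_1=t(1-|w_2|^2)^{\alpha/2}$, $z_1=\tau(1-|z_2|^2)^{\alpha/2}$ and $\varrho=|z_2-w_2|/|1-\bar z_2w_2|$. Then $|y|=|t\tau|(1-\varrho^2)^{\alpha/2}$. We use the Forelli--Rudin estimate
\[
\int_\D\frac{(1-|t|^2)^\beta}{|1-t\bar x|^{\gamma}}\,d\sigma(t)\simeq(1-|x|^2)^{2+\beta-\gamma},\qquad\beta>-1,\ \gamma>2+\beta .
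\]
Applied in the variable $t$, it bounds the left side of \eqref{FR} by a multiple of
\[
\int_\D\frac{(1-|w_2|^2)^{\alpha-(2+\alpha)b}}{|1-w_2\bar z_2|^{(2+\alpha)a}}\,(1-|\tau|^2+\varrho^2)^{-1-3\delta}\,d\sigma(w_2).
\]
The region $\varrho\ge1/2$ contributes $\lesssim(1-|z_2|^2)^{-(2+\alpha)\delta}$, by the same estimate. After a M\"obius change of variable, the region $\varrho<1/2$ contributes $\lesssim(1-|z_2|^2)^{-(2+\alpha)\delta}(1-|\tau|^2)^{-3\delta}$. This proves \eqref{FR}.

Since $p>4$, we can choose $q<4/3$ with $\theta=1-1/p-1/q>0$. Choose $b\in(q-1,1/3)$, and put $a=2-q$ and $s=b/q$. Apply H\"older's inequality for the measure $|k_z|^2d\sigma$, with exponents $p$, $q$ and $1/\theta$. By \eqref{Lp}, \eqref{FR} and Lemma \ref{tail},
\begin{align*}
\int_{d(z,w)>R}|TK_z(w)|K(w)^s\,d\sigma(w)
&\lesssim K(z)^{1/2}\Big(\int K(w)^b|k_z(w)|^{a}\,d\sigma(w)\Big)^{1/q}R^{-2\theta}\\
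&\lesssim R^{-2\theta}K(z)^s .
\end{align*}
The same holds for $T^*$. By Schur's test, the part of the integral kernel $\langle TK_w,K_z\rangle$ of $TP$ on which $d(z,w)>R$ defines an operator of norm $O(R^{-2\theta})$. The remaining part, compressed to $A^2(U^\alpha)$, is $S_\nu$ with $d\nu=1_{\{d\le R\}}\langle Tk_w,k_z\rangle\,d\lambda(z)\,d\lambda(w)$. Now apply Proposition \ref{band}.
\end{proof}

\section{A geometric decomposition of $\Omega$}

A \emph{net} is a maximal $r$-separated subset $X$ of $(\Omega,d)$, for some $r>0$. For each $R$, the balls of radius $R$ in $X$ have bounded cardinality. We say that $\Omega$ has \emph{property A} if for all $R,\eps>0$ there are $S>0$ and unit vectors $\eta_x$, $x\in X$, in a real Hilbert space such that
\[
\|\eta_x-\eta_y\|<\eps\ \text{ if }d(x,y)\le R,\qquad\eta_x\perp\eta_y\ \text{ if }d(x,y)>S .
\]
This is one of the standard equivalent forms of Yu's property A. It does not depend on the net, and it follows from finite asymptotic dimension; see \cite{Wi}.

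\begin{lem}\label{xi}
Suppose that $\Omega$ has property A. For each $\eps>0$ there are $R>0$ and a map $\xi$ as in Lemma \ref{comm} such that $\|\xi(z)\|=1$ for all $z$, and $\xi(z)\perp\xi(w)$ whenever $d(z,w)>R$.
\end{lem}
\begin{proof}
Take a net with $r=1$. Normalizing the functions $(2-d(\cdot,x))_+$ gives a uniformly Lipschitz partition of unity $(\chi_x)$ with bounded overlap. Choose $\eta_x$ for the parameters $4$ and $\eps'$, and put $\xi^0=\sum\chi_x\eta_x$. On $B(x_0,2)$ we have $\xi^0=\eta_{x_0}+\sum\chi_x(\eta_x-\eta_{x_0})$. Thus $\|\xi^0\|\ge1-\eps'$, and the derivative of $\xi^0$ has Hilbert--Schmidt norm $O(\eps')$. For small $\eps'$ we can take $\xi=\xi^0/\|\xi^0\|$ and $R=S+4$.
\end{proof}

The next criterion maps $\Omega$ into an amenable group of affine transformations.

\begin{prop}\label{affine}
Suppose there is $c>0$ such that
\begin{equation}\label{E}
z+v\in\Omega\qquad\text{whenever }z\in\Omega\text{ and }|v|_z<c .
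\end{equation}
Then $\Omega$ has property A.
\end{prop}
\begin{proof}
If $|w-z|_z<c/2$, then $w+v\in\Omega$ for all $v$ with $|v|_z<c/2$. This bounds the Kobayashi metric at $w$, so (Z1) gives $|\cdot|_w\le C_1|\cdot|_z$ for a constant $C_1\ge1$. If $|w-z|_z<c_1:=c/(2C_1)$, we may exchange $z$ and $w$, and so
\begin{equation}\label{slow}
C_1^{-1}|\cdot|_z\le|\cdot|_w\le C_1|\cdot|_z .
\end{equation}
A path from $z$ of length less than $r_0:=c_1/C_1$ therefore cannot leave the ellipsoid $\{|w-z|_z<c_1\}$. Hence $d(z,w)<r_0$ implies both $|w-z|_z<c_1$ and \eqref{slow}.

Let $G$ be the group of maps $\zeta\mapsto a+L\zeta$ of $\C^n$, where $L$ is upper triangular with positive diagonal. By the Gram--Schmidt process there is a unique such matrix $L(z)$ with $|L(z)\zeta|_z=|\zeta|$ for all $\zeta$. Let $F(z)\in G$ be the map $\zeta\mapsto z+L(z)\zeta$. Then
\[
F(z)^{-1}F(w)\,\zeta=L(z)^{-1}(w-z)+L(z)^{-1}L(w)\zeta .
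\]
This map has two properties.

(i) For each $R$, the elements $F(z)^{-1}F(w)$ with $d(z,w)\le R$ lie in a compact set $Q_R\subset G$. For $R<r_0$ this is what we just proved. In general, subdivide a geodesic.

(ii) For compact $Q\subset G$, the set $\{w:F(z)^{-1}F(w)\in Q\}$ has Riemannian volume at most $C(Q)$. Indeed, its Lebesgue measure is $\lesssim|\det L(z)|^2$, and on this set the density of the Riemannian volume is $\simeq|\det L(w)|^{-2}\lesssim|\det L(z)|^{-2}$.

Fix $R$, $\eps$ and a net $X$ with $r=1$. The group $G$ is solvable and hence amenable. So there is a real $\eta\in C_c(G)$, of norm one for left Haar measure, whose left translates by elements of $Q_R$ are within $\eps$ of $\eta$. Put
\[
\eta_x(s)=\eta(F(x)^{-1}s),\qquad X_s=\{x\in X:\eta_x(s)\ne0\},\qquad Q=\operatorname{supp}\eta .
\]
By (i), $\|\eta_x-\eta_y\|<\eps$ when $d(x,y)\le R$. If $x,y\in X_s$, then $F(x)^{-1}F(w)\in QQ^{-1}Q_1$ for all $w\in B(y,1/2)$. These balls are disjoint for different $y$, so (ii) shows that $X_s$ has at most $N$ points, with $N$ independent of $s$.

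For $x\in X_s$ let $C(x,s)$ be the set of points that can be reached from $x$ inside $X_s$ by steps of length at most $R$. Define $\eta'_x(s)=\eta_x(s)\delta_{C(x,s)}$, with values in $\ell^2$ of the set of finite subsets of $X$. These are unit vectors in a vector valued space $L^2(G)$. If $d(x,y)\le R$, then $\|\eta_x'-\eta_y'\|=\|\eta_x-\eta_y\|<\eps$. If $d(x,y)>NR$, then $\eta_x'\perp\eta_y'$.
\end{proof}

\begin{prop}\label{examples}
The following domains have property A:
\begin{enumerate}
\item convex domains, and more generally $\C$-convex domains, that contain no complex line;
\item the Thullen domains $U^\alpha$, $\alpha>0$;
\item smooth bounded pseudoconvex domains of finite type in $\C^2$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By \cite[Proposition 1]{NPZ}, the Kobayashi length of $v$ at $z$ is at least $1/(4t)$, where $t$ is the largest radius with $z+t\D v\subset\Omega$. Together with (Z1), this gives \eqref{E}.

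(2) The substitution $z_1=z(2/(1+w))^\alpha$, $z_2=(1-w)/(1+w)$ identifies $U^\alpha$ with $\{\re w>|z|^{2/\alpha}\}$. We check \eqref{E} on this domain. Its affine automorphisms $(z,w)\mapsto(e^{i\theta}t^{\alpha/2}z,tw+is)$ reduce the problem to the points $p=(x,1)$ with $0\le x<1$. By compactness we may assume that $x$ is near $1$. Put $y=|z|^2(\re w)^{-\alpha}$. By \eqref{ker}, near $(1,1)$ the function $\log K$ is the sum of $-3\log(1-y)$ and a smooth function. Also $y$ is strictly plurisubharmonic there. Hence
\[
|v|_p^2\gtrsim\frac{|\partial y(v)|^2}{(1-y(p))^2}+\frac{|v|^2}{1-y(p)} .
\]
If $|v|_p$ is small enough, Taylor's formula gives $y(p+v)<1$, as required.

(3) The Kobayashi distance is Gromov hyperbolic by a theorem of Fiacchi \cite{Fi}. By (Z1), so is $d$. A geodesic hyperbolic space in which each ball of a given radius is covered by a bounded number of unit balls has finite asymptotic dimension \cite{Ro}.
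\end{proof}

\section{The compactness of operators}

\begin{thm}\label{main}
For a domain $\Omega$ with bounded intrinsic geometry, the following are equivalent.
\begin{enumerate}
\item $\Omega$ has property A.
\item A bounded operator $T$ on $A^2(\Omega)$ is compact if and only if $T\in\T$ and $\widetilde T(z)\to0$ as $z\to\partial\Omega$.
\item Every $T\in\T$ such that $\|Tk_z\|\to0$ as $z\to\partial\Omega$ is compact.
\end{enumerate}
When these conditions hold, the Toeplitz operators with bounded symbols are norm dense in $\T$.
\end{thm}

For the ball, the density statement is due to Xia \cite{Xi}.

\begin{proof}
(1)$\Rightarrow$(2). A compact operator belongs to $\T$ by Proposition \ref{band}. Its Berezin transform vanishes at the boundary because $k_z\to0$ weakly.

For the converse, take $\xi$ and $R$ from Lemma \ref{xi}, and let $V_\eps$ be the corresponding isometry from Lemma \ref{comm}. The bounded operators $S$ on $L^2(\Omega)$ for which
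\[
\|(S\otimes1)V_\eps-V_\eps S\|\to0\qquad\text{as }\eps\to0
\]
form a norm closed algebra. It contains the bounded multiplication operators, and it contains $P$ by Lemma \ref{comm}. So it contains $TP$ for every $T\in\T$. Thus $T$ is the norm limit of the compressions to $A^2(\Omega)$ of
\[
V_\eps^*(TP\otimes1)V_\eps=\sum_j\xi_jTP\xi_j .
\]
This operator has integral kernel $\langle\xi(z),\xi(w)\rangle\langle TK_w,K_z\rangle$. Its compression is therefore $S_\nu$, where
\[
d\nu=a(z,w)\,d\lambda(z)\,d\lambda(w),\qquad a(z,w)=\langle\xi(z),\xi(w)\rangle\langle Tk_w,k_z\rangle .
\]
The function $a$ is bounded and vanishes when $d(z,w)>R$. Proposition \ref{band} now gives the density statement.

Suppose also that $\widetilde T\to0$. Then $\sup_w|a(z,w)|\to0$ as $z\to\partial\Omega$, by Proposition \ref{offdiag}. Split $\nu$ according to whether $z$ lies in a compact set $Y$. The first part gives a compact operator, since it is an integral of rank one operators of norm one against a finite measure. By Schur's test on $L^2(\lambda)$, the second part gives an operator of norm at most $v(R+1)\sup_{z\notin Y}|a(z,w)|$. Hence $S_\nu$ is compact, and so is $T$.

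(2)$\Rightarrow$(3) holds because $|\widetilde T(z)|\le\|Tk_z\|$.

(3)$\Rightarrow$(1). Let $X$ be a net with separation $r\ge4C_0$. By \eqref{mean}, the map $Jf=(\hat f(x))_{x\in X}$ is bounded from $A^2(\Omega)$ to $\ell^2(X)$. We claim that it is onto when $r$ is large. Let $\chi_x$ be $1$ on $B(x,r/4)$, supported in $B(x,r/2)$, with $|d\chi_x|\lesssim1/r$. Given $c\in\ell^2(X)$, put $F=\sum c_x\chi_xk_x$, so that $\hat F(x)=c_x$. By (Z3), $\|F-PF\|\lesssim\|c\|/r$. The function $F-PF$ is holomorphic on each $B(x,C_0)$, so \eqref{mean} gives $\|c-JPF\|\lesssim\|c\|/r$. The claim follows by iteration.

Suppose that $X$ does not have property A. By \cite[Theorem 1.3]{RW} there is a noncompact \emph{ghost} $a$ on $\ell^2(X)$. This means that $a$ is a norm limit of bounded matrices each supported in some set $\{d(x,y)\le R\}$, and that its entries $a_{xy}$ tend to $0$ at infinity in $X\times X$. Ghosts form an ideal in the $C^*$-algebra of such limits, so we may replace $a$ by $a^*a$ and assume $a\ge0$.

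The positive operator $T=J^*aJ$ belongs to $\T$ by Proposition \ref{band}. It is not compact, because $J$ has a bounded right inverse. By \eqref{mean} and Lemma \ref{tail}, the part of $Jk_z$ outside $B(z,R+C_0)$ has norm $O(1/R)$. The set $X\cap B(z,R+C_0)$ has bounded cardinality and leaves every finite set as $z\to\partial\Omega$. Hence $\widetilde T(z)=\langle aJk_z,Jk_z\rangle\to0$. Since $\|Tk_z\|^2\le\|T\|\widetilde T(z)$, statement (3) fails.
\end{proof}

Combining this with Proposition \ref{examples} and Theorem \ref{HWT}, we obtain the following.

\begin{co}\label{domains}
The characterization \eqref{S} holds on every domain listed in Proposition \ref{examples}. In particular, let $T$ be a bounded operator on $A^2(U^\alpha)$ that satisfies \eqref{Lp} or is a finite sum of finite products of Toeplitz operators with bounded symbols. Then $T$ is compact if and only if $\widetilde T(z)\to0$ as $z\to\partial U^\alpha$.
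\end{co}

\section{The failure of the compactness theorem}

In this section $p$ denotes a point, the letter $n$ is used for degrees, and $|Y|$ is the area of a planar set $Y$. We use two standard facts about smooth bounded pseudoconvex domains. First, $k_p\to0$ weakly as $p\to\partial\Omega$ (see \cite{CS}). Second, every strongly pseudoconvex boundary point is a peak point for the holomorphic functions continuous on $\overline\Omega$ \cite{HaS}.

Fix a smooth convex function $\gamma$ on $[0,\infty)$ with $\gamma=0$ on $[0,1]$, $\gamma'>0$ on $(1,\infty)$, and $\gamma(4)=1$.

\subsection{Polynomial symbols in $\C^2$}

On a Hartogs domain, each degree in the fibre variable gives a magnetic Schr\"odinger operator on the base. Christ and Fu \cite{CF} found that degrees at which all the fluxes are nearly integers obstruct compactness. We use their mechanism, and show that the normalized kernels give these degrees vanishing weight.

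\begin{thm}\label{exA}
There is a smooth bounded pseudoconvex domain $\Omega\subset\C^2$, with coordinates $(z,w)$, on which $T=T_{\bar z}T_z-T_zT_{\bar z}$ is positive and not compact, while $\widetilde T(p)\to0$ as $p\to\partial\Omega$.
\end{thm}
\begin{proof}
\emph{Step 1: the domain.} Let $(a_j)_{j\ge1}$ be dense in $\D$. Let $B_j$ be the open disc with center $a_j$ and radius $\eta_j=\exp(-2^{j+3})$. Let $\ell_j$ be the convolution of $\log|z-a_j|$ with a smooth radial probability density that is positive exactly on $\{|z|<\eta_j\}$. Then $\ell_j\ge\log|z-a_j|$, with equality off $B_j$. Its Laplacian is positive exactly on $B_j$ and has mass $2\pi$. Put $q_0=1$, and choose multiples $q_j$ of $jq_{j-1}$ with $q_j\ge2^jq_{j-1}(1+\|\ell_j\|_{C^j(|z|\le3)})$. Then $\psi=\sum\ell_j/q_j$ is smooth and subharmonic on $\{|z|<3\}$, and there
\begin{equation}\label{q}
q_j\sum_{l>j}\frac{1+|\ell_l|}{q_l}\le2^{-j}.
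\end{equation}
Put $D=\{|z|<2\}$ and $\phi=\psi-\frac12\log(1-\gamma(|z|^2))$, and define
\[
\Omega=\{|w|^2e^{2\psi(z)}+\gamma(|z|^2)<1\}=\{z\in D,\ |w|<e^{-\phi(z)}\}.
\]
The first description shows that $\Omega$ is smooth, bounded and pseudoconvex. The function $\Delta\phi$ is positive exactly off $W=\overline\D\setminus\bigcup B_j$, and every boundary point with $z\notin W$ is strongly pseudoconvex.

For $n\ge1$ let $H_n$ be the space of holomorphic functions on $D$ with $\|f\|_n^2=\int|f|^2e^{-2n\phi}\,d\sigma<\infty$. Then $A^2(\Omega)=\bigoplus_nw^{n-1}H_n$. We have $T=H^*H$, where $Hf=(I-P)(\bar zf)$, and $T$ preserves each summand. The norm of $H$ on the $n$th summand is
\[
h_n=\sup_{f\in H_n,\ \|f\|_n=1}\ \inf_{G\in H_n}\|\bar zf-G\|_n .
\]

\emph{Step 2: $T$ is not compact.} Let $n=q_j$ and $f=\prod_{l\le j}(z-a_l)^{n/q_l}$. By \eqref{q}, $|f|e^{-n\phi}\le e$ on $D$, and $|f|e^{-n\phi}\ge1/e$ on $W_j=\D\setminus\bigcup_{l\le j}\overline{B_l}$. Let $\theta_l$ be $0$ for $|z-a_l|\le2\eta_l$, be $1$ for $|z-a_l|\ge\sqrt{\eta_l}$, and be affine in $\log|z-a_l|$ in between. Then $\|\nabla\theta_l\|_2^2\lesssim2^{-l}$. Fix a nonnegative $\theta_0\in C_c^\infty(\D)$ equal to $1$ on $\frac12\D$, and put $\chi=\min(\theta_0,\dots,\theta_j)$. Then $\chi$ has compact support in $W_j$, and $\int\chi\gtrsim1$ and $\|\nabla\chi\|_2\lesssim1$ uniformly in $j$. For $G\in H_n$ the function $G/f$ is holomorphic on $W_j$. Hence
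\[
\int\chi\,d\sigma=\Big|\int(\bar z-G/f)\,\frac{\partial\chi}{\partial\bar z}\,d\sigma\Big|\lesssim\|\bar zf-G\|_n .
\]
Since $\|f\|_n\lesssim1$, we get $h_{q_j}\gtrsim1$ for all $j$. So $T$ is not compact.

\emph{Step 3: the degrees where $h_n$ is large.} Fix $\beta>0$, and put $S=\{n:h_n>\beta\}$ and $L=4/\beta^2$. Let $\nabla_n=(\partial_x+in\phi_y,\ \partial_y-in\phi_x)$, where $z=x+iy$. Integration by parts gives
\[
4\|(\partial_z-n\phi_z)u\|_2^2=\|\nabla_nu\|_2^2+n\int\Delta\phi\,|u|^2\,d\sigma,\qquad u\in C_c^\infty(D).
\]
If the right side is at least $L\|u\|_2^2$ for all $u$, H\"ormander's duality argument solves $\partial v/\partial\bar z=f$ with $\|v\|_n\le\beta\|f\|_n$, and then $h_n\le\beta$. So for each $n\in S$ there is $u_n\in C_c^\infty(D)$ with
\[
\|u_n\|_2=1,\qquad\|\nabla_nu_n\|_2^2+n\int\Delta\phi\,|u_n|^2\,d\sigma\le L .
\]
Since $|\nabla|u_n||\le|\nabla_nu_n|$, Sobolev's inequality gives $\int_Y|u_n|^2\le C_L|Y|^{1/2}$ for every measurable $Y$. We also have $\int_{\{\Delta\phi>t\}}|u_n|^2\le L/(nt)$ for every $t>0$. Together these show that $\int_{D\setminus W}|u_n|^2\to0$ as $n\to\infty$ in $S$.

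For $x\in W$ and $0<\eps<1/2$, let $Q(x)$ be the square $x+[0,\eps]^2$, and let $\Phi(x)=\int_{Q(x)}\Delta\phi\,d\sigma$. Parallel transport for $\nabla_n$ around $\partial Q(x)$ gives
\[
|e^{in\Phi(x)}-1|\,|u_n(x)|\le\int_{\partial Q(x)}|\nabla_nu_n|\,ds .
\]
Squaring and integrating in $x$, we get $\int_W|e^{in\Phi}-1|^2|u_n|^2\le16\eps^2L$. Given $\tau>0$, put
\[
N_x=\{n\ge1:|e^{in\Phi(x)}-1|<\tau\}.
\]
If $16\eps^2L\le\tau^2/4$ and $n\in S$ is large, then $\{x\in W:n\in N_x\}$ carries at least half the mass of $|u_n|^2$. Therefore
\begin{equation}\label{big}
|\{x\in W:n\in N_x\}|\ge c_L:=(2C_L)^{-2}.
\end{equation}

\emph{Step 4: the Berezin transform.} Let $p\to p_0=(z_0,w_0)\in\partial\Omega$. Since $T_{\bar z}k_p=\overline{z(p)}k_p$, we have
\begin{equation}\label{var}
\widetilde T(p)=\|(z-z(p))k_p\|^2 .
\end{equation}
If $z_0\notin W$, let $g$ be a peak function for $p_0$. Then $\int g|k_p|^2\,d\sigma=g(p)\to1$. So $|k_p|^2d\sigma$ tends to the point mass at $p_0$, and $\widetilde T(p)\to0$.

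Suppose $z_0\in W$. Let $\pi_p(n)$ be the squared norm of the component of $k_p$ in $w^{n-1}H_n$. Equivalently, $\pi_p(n)K(p)$ is the value on the diagonal of the reproducing kernel of this summand. Then $\pi_p$ is a probability measure, and $\widetilde T(p)\le\beta^2+\|T\|\pi_p(S)$. It suffices to prove that $\pi_p(S)\to0$.

Let $0<s<1$, and let $j$ satisfy $|a_j-z_0|\ge s$. For $1\le\nu\le j$ put $m_\nu=\nu q_j/j$ and
\[
g_\nu=w^{m_\nu}(z-a_j)\prod_{l<j}(z-a_l)^{m_\nu/q_l}.
\]
This is a polynomial. By \eqref{q}, $|g_\nu|\le e|z-a_j|^{1-\nu/j}\le3e$ on $\Omega$. Since $z_0\in W$, we also have $|g_\nu(p_0)|\ge s/e$. Multiplication by $g_\nu$ maps the $n$th summand into the $(n+m_\nu)$th. By the extremal property of reproducing kernels, there is an absolute constant $c>0$ such that, for $p$ near $p_0$,
\begin{equation}\label{shift}
\pi_p(n+m_\nu)\ge cs^2\pi_p(n)\qquad\text{for all $n\ge1$ and }1\le\nu\le j .
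\end{equation}
Summing over $\nu$ and taking $j$ large shows that $\pi_p(n)\to0$ for each fixed $n$.

Let $W'$ be the set of $x\in W$ such that $Q(x)\subset\D$, $\operatorname{dist}(Q(x),z_0)\ge s$, and $\partial Q(x)$ meets no $B_l$. The points $x\notin B_l$ for which $\partial Q(x)$ meets $B_l$ have area $O(\eps\eta_l)$. So $|W\setminus W'|\lesssim s^2+\eps$. Fix $s$, depending only on $L$, so that $|W\setminus W'|\le c_L/2$ for all small $\eps$. Then take any $\tau>0$, and choose $\eps$ so small that \eqref{big} also holds.

For $x\in W'$ we have $\Phi(x)=2\pi\sum_{B_l\subset Q(x)}1/q_l$, and infinitely many $B_j$ lie in $Q(x)$. For such $j$, \eqref{q} gives
\[
m_\nu\Phi(x)\equiv2\pi\nu/j+O(2^{-j})\pmod{2\pi}.
\]
When $j$ is large, each integer therefore lies in $O(\tau j)$ of the sets $N_x+m_\nu$. By \eqref{shift},
\[
cs^2j\,\pi_p(N_x)\le\sum_{\nu=1}^j\pi_p(N_x+m_\nu)\lesssim\tau j
\]
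for $p$ near $p_0$. So $\limsup_{p\to p_0}\pi_p(N_x)\lesssim\tau/s^2$. By \eqref{big}, all but finitely many $n\in S$ satisfy $|\{x\in W':n\in N_x\}|\ge c_L/2$. Fatou's lemma now gives
\[
\frac{c_L}2\limsup_{p\to p_0}\pi_p(S)\le\limsup_{p\to p_0}\int_{W'}\pi_p(N_x)\,d\sigma(x)\lesssim\frac\tau{s^2}.
\]
Since $c_L$ and $s$ do not depend on $\tau$, we conclude that $\pi_p(S)\to0$.
\end{proof}

\subsection{A domain of finite type in $\C^3$}

For $z\in\C^2$ put $f(z)=z_1^3+z_2^3$ and $\rho(z)=|f(z)|^2+|z|^8$. The domain
\begin{equation}\label{ft}
\Omega=\{(z,w)\in\C^2\times\C:\rho(z)+|w|^2<1\}
\end{equation}
is bounded and pseudoconvex with real analytic boundary, so it has finite type \cite{DF}. The proof below uses logarithmic factors in the norms of certain polynomials. Factors of this kind were first found by Herbort \cite{He}.

\begin{thm}\label{exB}
On the domain \eqref{ft} there is $u\in L^\infty(\Omega)$ such that $T=T_{\bar u}T_u-T_uT_{\bar u}$ is not compact, while $\widetilde T(p)\to0$ as $p\to\partial\Omega$.
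\end{thm}
\begin{proof}
\emph{Step 1: norms.} Let $\mathcal P_j$ be the space of homogeneous polynomials of degree $j$ in $z$. Then $A^2(\Omega)$ is the orthogonal sum of the blocks $w^n\mathcal P_j$. Put $\kappa(z)=|f(z)|/|z|^3$. As a function on the projective line, $\kappa$ has three simple zeros, at the points $\zeta=z_2/z_1$ with $\zeta^3=-1$. For $F\in\mathcal P_j$ and $n\ge2$,
\begin{align}
\|w^nF\|^2&=\frac\pi{n+1}\int_{S^3}|F|^2\int_0^\infty r^{2j+3}(1-r^6\kappa^2-r^8)_+^{n+1}\,dr\,dS\notag\\
&\simeq n^{-1-(j+2)/3}\int_{S^3}|F|^2(\kappa^2+n^{-1/4})^{-(j+2)/3}\,dS,\label{norm}
\end{align}
with constants depending on $j$. The comparison holds ray by ray, because the inner integral is comparable to its part over $r\le c(n\kappa^2+n^{3/4})^{-1/6}$, for any fixed small $c>0$. In particular, for each $m\ge0$,
\[
\|w^nf^m\|^2\simeq n^{-m-5/3},\qquad\|w^nf^mz_1\|^2=\|w^nf^mz_2\|^2\simeq n^{-m-2}\log n .
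\]
Let $e^0_{n,m}$, $e^1_{n,m}$ and $e^2_{n,m}$ be the normalizations of $w^nf^m$, $w^nf^mz_1$ and $w^nf^mz_2$. The symmetry $z_2\mapsto e^{2\pi i/3}z_2$ shows that $e^1_{n,m}\perp e^2_{n,m}$, so all these vectors are orthonormal. Since $\big||z_1|^2-|z_2|^2\big|\le|f|^{2/3}$ and $t^{1/3}\le1+t$, we have at every point of $\Omega$
\begin{equation}\label{blind}
\big||e^1_{n,m}|^2-|e^2_{n,m}|^2\big|\le\frac{C_m}{\log n}(n|f|^2)^{1/3}|e^0_{n,m}|^2\le\frac{C_m'}{\log n}\big(|e^0_{n,m}|^2+|e^0_{n,m+1}|^2\big).
\end{equation}
Let $\Pi$ be the orthogonal projection onto the closed span of all the $e^1_{n,m}$ and $e^2_{n,m}$.

\emph{Step 2: two cutoffs.} For $N\ge512$ put $\tau=N^{-1/8}$ and
\[
\Sigma_N=\Big\{|w|^2>1-\frac2N,\ \rho+|w|^2<1-\frac1N\Big\},\qquad\Gamma_N=\Big\{\tau\log N<\kappa<\frac1{\log N}\Big\}.
\]
Multiplication by the indicators of these sets preserves the orthogonality of the blocks. For $G\in w^n\mathcal P_j$ and $x=(n+1)/N$,
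\begin{equation}\label{shell}
\|1_{\Sigma_N}G\|^2\le\min\big(2x,\ e^{-x},\ 4^{-j}e^{512x}\big)\|G\|^2 .
\end{equation}
The first two bounds come from integrating in $w$ with $z$ fixed. For the third, note that $\rho<1/N$ on $\Sigma_N$. The map $z\mapsto2z$ sends $\{\rho<1/N\}$ into $\{\rho<256/N\}$, where $(1-\rho)^{n+1}\ge e^{-512x}$.

We claim that
\begin{equation}\label{neck}
\|1_{\Sigma_N\cap\Gamma_N}(I-\Pi)\|_{A^2\to L^2}\to0\qquad\text{as }N\to\infty .
\end{equation}
By \eqref{shell} it is enough to consider a block with $j$ fixed and $n\simeq N$, and we may drop $\Sigma_N$. Expand $F(1,\zeta)=\sum_{a\le j}c_a(\zeta-\zeta_0)^a$ at each of the three roots $\zeta_0$. Near $\zeta_0$ we have $\kappa\simeq|\zeta-\zeta_0|$. So by \eqref{norm}, after removal of a scalar factor, the squared norm on the block is comparable to
\[
\sum_{\zeta_0}\sum_{a\le j}|c_a|^2I_a,\qquad I_a=\int_0^{1/2}t^{2a+1}(t^2+\tau^2)^{-(j+2)/3}\,dt .
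\]
The set $\Gamma_N$ corresponds to $\tau\log N\lesssim t\lesssim1/\log N$. This range contributes $o(I_a)$ to $I_a$ unless $j=3a+1$. Hence the claim holds on blocks with $j\not\equiv1\pmod3$.

Let $j=3m+1$. Then $I_a\gtrsim\tau^{-2}$ for $a<m$, $I_m\simeq\log N$, and $I_a\simeq1$ for $a>m$. The complement of the above range contributes only $O(\log\log N)$ to $I_m$. Therefore
\begin{equation}\label{conc}
\|(1-1_{\Gamma_N})F_0\|=o(\|F_0\|)\qquad\text{for }F_0\in f^m\mathcal P_1 .
\end{equation}
Let $F\perp f^m\mathcal P_1$ have norm one. Its coefficients $c_a$ with $a<m$ are $O(\tau)$. The common kernel of these coefficient functionals is $f^m\mathcal P_1$. So $F=F_0+F_1$, where $F_0\in f^m\mathcal P_1$, all coefficients of $F_1$ are $O(\tau)$, and those with $a<m$ agree with the coefficients of $F$. It follows that $\|F_1\|=O(1)$ and $\|1_{\Gamma_N}F_1\|=o(1)$. By \eqref{conc},
\[
\|F_0\|^2=-\langle F_1,F_0\rangle=o(\|F_0\|).
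\]
Thus $\|F_0\|=o(1)$ and $\|1_{\Gamma_N}F\|=o(1)$. This proves \eqref{neck}.

\emph{Step 3: the symbol.} Put $u_N=1_{\Sigma_N\cap\Gamma_N}\,z_2\bar z_1/|z|^2$. The operator $T_{u_N}$ is compact and preserves the blocks. By \eqref{neck}, $\|T_{u_N}-\Pi T_{u_N}\Pi\|\to0$. Choose $N_1,N_2,\dots$ with $N_{\nu+1}\ge2N_\nu$ so that these norms are summable. The sets $\Sigma_{N_\nu}$ are disjoint, so $u=\sum u_{N_\nu}$ is bounded. Moreover $T_u$ differs from $T_0=\Pi T_u\Pi$ by a compact operator. The symmetry $z_2\mapsto e^{2\pi i/3}z_2$ shows that
\[
T_0=\sum_{n,m}c_{n,m}\,e^2_{n,m}\otimes e^1_{n,m},\qquad c_{n,m}=\sum_\nu\int_{\Sigma_{N_\nu}\cap\Gamma_{N_\nu}}\frac{|z_2|^2}{|z|^2}\,|e^1_{n,m}|^2\,d\sigma .
\]
So, up to a compact operator, $T$ equals
\[
T_1=\sum_{n,m}c_{n,m}^2\big(e^1_{n,m}\otimes e^1_{n,m}-e^2_{n,m}\otimes e^2_{n,m}\big).
\]

On $\Gamma_N$ we have $|z_2|^2/|z|^2\to1/2$ as $N\to\infty$. The set $\{\rho<1/(2N)\}$ carries a fixed share of the mass of $e^1_{N,0}$, by the remark after \eqref{norm}. Over this set, $\Sigma_N$ carries a fixed share of the integral of $|w|^{2N}$ on each fibre. Together with \eqref{conc}, this gives $c_{N_\nu,0}\gtrsim1$ for large $\nu$. Hence $T_1$ is not compact.

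It remains to estimate
\[
\widetilde T_1(p)=\frac1{K(p)}\sum_{n,m}c_{n,m}^2\big(|e^1_{n,m}(p)|^2-|e^2_{n,m}(p)|^2\big).
\]
By \eqref{shell} and the lacunarity of $(N_\nu)$, $\sup_nc_{n,m}\to0$ as $m\to\infty$. By Bessel's inequality, the terms with $m>m_0$ therefore contribute at most $\eps$ when $m_0$ is large. By \eqref{blind} and Bessel's inequality, the terms with $m\le m_0$ and $n>n_0$ contribute at most $C(m_0)/\log n_0$. The finitely many remaining terms tend to $0$ as $p\to\partial\Omega$, as does the Berezin transform of the compact operator $T-T_1$.
\end{proof}

\subsection{A single Toeplitz operator in $\C^3$}

The last example is modelled on a disc with many tiny holes, whose size is close to the critical size of Cioranescu and Murat \cite{CM}. Every normalized kernel has almost no mass in a certain region away from the holes, but the constant function has a fixed share of its mass there.

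\begin{thm}\label{exC}
There are a smooth bounded pseudoconvex domain $\Omega\subset\C^3$ and a Borel set $E\subset\Omega$ such that $T_{1_E}$ is not compact, while $\int_E|k_p|^2\,d\sigma\to0$, and hence $\|T_{1_E}k_p\|\to0$, as $p\to\partial\Omega$.
\end{thm}
\begin{proof}
\emph{Step 1: the model.} For a large integer $M$ put
\[
\Lambda=\overline\D\cap M^{-1}\mathbb Z[i],\quad b(z)=\prod_{a\in\Lambda}(z-a),\quad\delta(z)=\operatorname{dist}(z,\Lambda),\quad L=M^2\sqrt{\log M}.
\]
Comparison with a Riemann sum gives $|b|=\delta e^{O(M^2)}$ on $\overline\D$. Define
\begin{align*}
Y_M&=\{(z,\zeta):|z|\le1,\ |\zeta|\le1,\ |b(z)\zeta|\le e^{-L}\},\\
Z&=\{z:|z|\le1/2,\ \delta(z)\ge1/(4M)\},\\
Y_M'&=\{(z,\zeta):z\in Z,\ |b(z)\zeta|\le e^{-L}/2\}\subset Y_M .
\end{align*}
Integration in $\zeta$ gives, for $l\ge0$,
\[
\int_{Y_M}|\zeta^lb^{l+1}G(z)|^2\,d\sigma=\frac{\pi e^{-(2l+2)L}}{l+1}\int_\D|G|^2\omega_l\,d\sigma,\qquad\omega_l=\min(1,e^L|b|)^{2l+2}.
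\]
We have $\omega_l=1$ where $\delta\ge e^{-L/2}$, and $\omega_l\le e^{4L}\delta^2$ on $\D$. For $t_a\ge0$ it follows that
\begin{equation}\label{gram}
\int_\D\Big(\sum_a\frac{t_a}{|z-a|}\Big)^2\omega_l\,d\sigma\lesssim L\sum_at_a^2,\qquad\int_Z\Big(\sum_a\frac{t_a}{|z-a|}\Big)^2d\sigma\lesssim M^2\sum_at_a^2 .
\end{equation}
Indeed, the diagonal entries of these two quadratic forms are $O(L)$ and $O(\log M)$. The other entries are $O(\log(4/|a-a'|))$, and so have row sums $O(M^2)$.

Let $\mathcal G_M$ be the span of the functions $z^j$, $0\le j\le M$, and $1/(z-a)$, $a\in\Lambda$.

\emph{Step 2: the domain.} The function $\rho_M=\gamma(|z|^2)+\gamma(|\zeta|^2)+\gamma(e^{2L}|b\zeta|^2)$ is smooth and plurisubharmonic. Its zero set is $Y_M$, which contains a neighborhood of $0$. With $x=(z,\zeta)$ and $|x|<3$, put
\[
\rho(x)=\gamma(|x|^2)+\sum_{M\ge M_0}c_M\rho_M(x/s_M),\qquad\Omega=\{(x,w):\rho(x)+|w|^2<1\}.
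\]
We start with $N_{M_0-1}=M_0$ and choose positive numbers $s_M$, $c_M$ and integers $N_M$ inductively, in this order.
\begin{enumerate}
\item $s_MY_M$ lies in the unit ball and in all the earlier sets $s_{M'}Y_{M'}$.
\item The $M$th term of $\rho$ has $C^M$ norm at most $2^{-M}N_{M-1}^{-2}$ on $\{|x|\le3\}$.
\item $N_M\ge2N_{M-1}$, and for all $F=\zeta^lb^{l+1}G$ with $l\le M$ and $G\in\mathcal G_M$,
\[
\int_{\C^2\setminus Y_M}|F|^2(1-c_M\rho_M)_+^{N_M/M}\,d\sigma\le\frac1M\int_{Y_M}|F|^2\,d\sigma .
\]
\end{enumerate}
Condition (3) holds for large $N_M$ by dominated convergence, because these polynomials $F$ lie in a finite dimensional space. For large $M_0$, $\rho$ is a small $C^1$ perturbation of $\gamma(|x|^2)$. So $\Omega$ is a smooth bounded pseudoconvex domain. On $s_MY_M$ we have $\rho\le2^{-M}N_M^{-2}$. Hence
\[
E_M=s_MY_M'\times\{1/N_M\le1-|w|^2\le2/N_M\}
\]
is a compact subset of $\Omega$.

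For given $M$ we work in the coordinates $x/s_M$. The space $A^2(\Omega)$ is the orthogonal sum of blocks indexed by $(n,l)$. The block $(n,l)$ consists of the functions $w^n\zeta^lb^{l+1}G(z)$ with $b^{l+1}G$ holomorphic. Multiplication by $1_{E_M}$ preserves the orthogonality of the blocks.

If $n\notin[N_M/M,MN_M]$, integration in $w$ shows that a unit vector of the block has mass $o(1)$ in $E_M$ as $M\to\infty$. For the other $n$ we have $(1-\rho)^{n+1}=1+o(1)$ uniformly on $Y_M$. After removal of a scalar factor, the norm on the block then takes the form
\begin{equation}\label{split}
\|G\|^2=(1+o(1))\int_\D|G|^2\omega_l\,d\sigma+\|G\|_{\rm out}^2,
\end{equation}
where the last term is the contribution of the complement of $Y_M$. By (3), this term is $o(\|G\|^2)$ when $G\in\mathcal G_M$ and $l\le M$. The mass in $E_M$ is at most $(1+o(1))4^{-l-1}\int_Z|G|^2\,d\sigma$.

For $n=N_M$, $l=0$ and $G=1$, the set $E_M$ carries a fixed share of the mass, since $|Z|\gtrsim1$. These functions are orthogonal for different $M$. So $T_{1_E}$ is not compact whenever $E$ contains infinitely many of the $E_M$.

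\emph{Step 3: $\sup_p\|1_{E_M}k_p\|\to0$ as $M\to\infty$.} By continuity we may assume that the first coordinate $z_0$ of $p$ is not in $\Lambda$. The number $\|1_{E_M}k_p\|^2$ is an average over the blocks of the mass in $E_M$ of the normalized reproducing kernel $G$ of the block at $z_0$. By Step 2, it suffices to show that $\int_Z|G|^2\to0$ for fixed $l$, uniformly in $z_0$ and in $n\in[N_M/M,MN_M]$.

Let $\mathcal K(z_0)=\sup|F(z_0)|^2/\|F\|^2$, where $F$ runs over the block. If $|z_0|\le1$, take
\[
F(z)=\sum_a\frac1{\overline{(z_0-a)}\,(z-a)}.
\]
By \eqref{gram} and \eqref{split}, $\mathcal K(z_0)\gtrsim L^{-1}\sum_a|z_0-a|^{-2}\gtrsim\sqrt{\log M}$. If $|z_0|>1$, the choice $F=z^M$ gives $\mathcal K(z_0)\gtrsim M|z_0|^{2M}$. In both cases $|\langle G,z^j\rangle|=|z_0|^j\mathcal K(z_0)^{-1/2}\to0$ for each fixed $j$. By \eqref{split} and the Cauchy--Schwarz inequality,
\begin{equation}\label{mom}
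\int_\D G\bar z^j\omega_l\,d\sigma\to0\qquad\text{for each }j\ge0 .
\end{equation}

Let $\chi$ be $0$ where $\delta\le e^{-L/2}$, be $1$ where $\delta\ge e^{-L/4}$, and be affine in $\log\delta$ in between. Let $t_a$ be the integral of $|G\,\partial\chi/\partial\bar z|$ over the part of $\D$ within $e^{-L/4}$ of $a$. Near each $a$ the Dirichlet integral of $\chi$ is $O(1/L)$, so $\sum t_a^2\lesssim1/L$. Write $\chi G=G_0+G_1$ on $\D$, where $G_1$ is the Cauchy transform of $1_\D G\,\partial\chi/\partial\bar z$ and $G_0$ is holomorphic. On $Z$ we have $|G_1|\lesssim\sum t_a/|z-a|$. Using \eqref{gram},
\[
\|G_1\|_{L^1(\D)}+\|G_1\|_{L^2(Z)}\lesssim\sum_at_a+M\Big(\sum_at_a^2\Big)^{1/2}\lesssim\frac M{\sqrt L}\to0 .
\]
The function $(\chi-\omega_l)G$ is bounded in $L^2(\D)$ and supported in a set whose area tends to $0$. So $G_0$ is bounded in $L^1(\D)$, and by \eqref{mom} each of its Taylor coefficients tends to $0$. Thus $G_0\to0$ uniformly on $\{|z|\le1/2\}$. Since $G=G_0+G_1$ on $Z$, we get $\int_Z|G|^2\to0$.

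\emph{Step 4: conclusion.} Let $E$ be the union of infinitely many $E_M$, chosen so that the numbers $\sup_p\|1_{E_M}k_p\|^2$ are summable. Each $E_M$ is compact, so $\|1_{E_M}k_p\|\to0$ as $p\to\partial\Omega$. By dominated convergence, $\int_E|k_p|^2\,d\sigma\to0$.
\end{proof}

\section{Generalizations and remarks}

\paragraph{1}
The domain of Theorem \ref{exA} also answers a question of Tikaradze \cite{Ti}. He asks for a smooth domain whose $\db$-Neumann operator is not compact, but on which every operator generated by Toeplitz operators with symbols in $C(\overline\Omega)$ has a Berezin transform continuous up to the boundary. By \eqref{var}, any weak limit $\mu$ of $|k_p|^2d\sigma$ as $p\to(z_0,w_0)$ is supported in the disc $\{z_0\}\times\{|w|\le|w_0|\}$. Since $\int w\,d\mu=w_0$, it is the point mass at $(z_0,w_0)$. Hence $\|T_uk_p-u(z_0,w_0)k_p\|\to0$ for all $u\in C(\overline\Omega)$, which gives the continuity. The $\db$-Neumann operator is not compact, since otherwise the Hankel operator $H$ in that proof would be compact.

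\medskip
\paragraph{2}
Theorem \ref{main} is biholomorphically invariant. Corollary \ref{domains} therefore covers all bounded homogeneous domains, which are biholomorphic to convex Siegel domains. It also covers those generalized Thullen domains proposed in \cite[Section 6]{HW} that are convex. We do not know of a domain that has bounded intrinsic geometry and lacks property A.

\medskip
\paragraph{3}
The examples in Theorems \ref{exA} and \ref{exB} are commutators. We have not decided whether the Berezin transform detects the compactness of a \emph{single} Toeplitz operator with bounded symbol on every domain of finite type, or on every smooth bounded pseudoconvex domain in $\C^2$. We have also not treated the spaces $A^p$ with $p\ne2$.

\begin{thebibliography}{99}
\bibitem{AZ} S. Axler and D. Zheng, \emph{Compact operators via the Berezin transform}, Indiana Univ. Math. J. 47 (1998).
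\bibitem{BM} F. Batayneh and M. Mitkovski, \emph{Localized frames and compactness}, arXiv:1409.5921.
\bibitem{COT} W. Chen, H. Ouyang and X. Tang, \emph{Toeplitz operators on Bergman spaces of bounded domains with bounded intrinsic geometry}, arXiv:2612.14332.
\bibitem{CF} M. Christ and S. Fu, \emph{Compactness in the $\db$-Neumann problem, magnetic Schr\"odinger operators, and the Aharonov--Bohm effect}, Adv. Math. 197 (2005).
\bibitem{CM} D. Cioranescu and F. Murat, \emph{Un terme \'etrange venu d'ailleurs}, Coll\`ege de France Seminar, Vol. II, Pitman, 1982.
\bibitem{CS} \v Z. \v Cu\v ckovi\'c and S. \c Sahuto\u glu, \emph{Axler--Zheng type theorem on a class of domains in $\C^n$}, Integral Equations Operator Theory 77 (2013); erratum, 79 (2014).
\bibitem{DGZ} F. Deng, Q. Guan and L. Zhang, \emph{Properties of squeezing functions and global transformations of bounded domains}, Trans. Amer. Math. Soc. 368 (2016); arXiv:1302.5307.
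\bibitem{DF} K. Diederich and J. E. Forn\ae ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. 107 (1978).
\bibitem{DS} N. Do\u gan and S. \c Sahuto\u glu, \emph{Compactness of Hankel and Toeplitz operators on convex Reinhardt domains in $\C^2$}, arXiv:2501.02339.
\bibitem{En} M. Engli\v s, \emph{Compact Toeplitz operators via the Berezin transform on bounded symmetric domains}, Integral Equations Operator Theory 33 (1999).
\bibitem{Fi} M. Fiacchi, \emph{Gromov hyperbolicity of pseudoconvex finite type domains in $\C^2$}, Math. Ann. 382 (2022).
\bibitem{Ha} R. Hagger, \emph{Limit operators, compactness and essential spectra on bounded symmetric domains}, arXiv:1801.08442.
\bibitem{HS} R. Hagger and C. Seifert, \emph{Limit operators techniques on general metric measure spaces of bounded geometry}, arXiv:1908.01985.
\bibitem{HaS} M. Hakim and N. Sibony, \emph{Quelques conditions pour l'existence de fonctions pics dans des domaines pseudoconvexes}, Duke Math. J. 44 (1977).
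\bibitem{He} G. Herbort, \emph{Logarithmic growth of the Bergman kernel for weakly pseudoconvex domains in $\C^3$ of finite type}, Manuscripta Math. 45 (1983).
\bibitem{HW} Z. Huo and B. D. Wick, \emph{Compactness of operators on the Bergman space of the Thullen domain}, arXiv:1810.05899.
\bibitem{LW} Y. Li and Z. Wang, \emph{Compact Toeplitz operators via the Berezin transform on radial weighted Bergman spaces}, arXiv:2608.23733.
\bibitem{Lo} S. Looi, \emph{When the Berezin transform fails to detect compactness: Toeplitz operators with $L^1$ symbols on weighted Bergman spaces}, arXiv:2608.09131.
\bibitem{MW} M. Mitkovski and B. D. Wick, \emph{A reproducing kernel thesis for operators on Bergman-type function spaces}, J. Funct. Anal. 267 (2014).
\bibitem{NPZ} N. Nikolov, P. Pflug and W. Zwonek, \emph{Estimates for invariant metrics on $\C$-convex domains}, Trans. Amer. Math. Soc. 363 (2011).
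\bibitem{Ro} J. Roe, \emph{Hyperbolic groups have finite asymptotic dimension}, Proc. Amer. Math. Soc. 133 (2005).
\bibitem{RW} J. Roe and R. Willett, \emph{Ghostbusting and property A}, J. Funct. Anal. 266 (2014).
\bibitem{Su} D. Su\'arez, \emph{The essential norm of operators in the Toeplitz algebra on $A^p(\B_n)$}, Indiana Univ. Math. J. 56 (2007).
\bibitem{Ti} A. Tikaradze, \emph{On regularity of the Berezin transform on smooth pseudoconvex domains}, arXiv:2007.12992.
\bibitem{WX} Y. Wang and J. Xia, \emph{Essential commutants on strongly pseudo-convex domains}, J. Funct. Anal. 280 (2021).
\bibitem{Wi} R. Willett, \emph{Some notes on property A}, arXiv:math/0612492.
\bibitem{Xi} J. Xia, \emph{Localization and the Toeplitz algebra on the Bergman space}, J. Funct. Anal. 269 (2015).
\bibitem{Z1} A. Zimmer, \emph{Compactness of the $\db$-Neumann problem on domains with bounded intrinsic geometry}, J. Funct. Anal. 281 (2021).
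\bibitem{Z2} A. Zimmer, \emph{Hankel operators on domains with bounded intrinsic geometry}, J. Geom. Anal. 33 (2023).
\end{thebibliography}
\end{document}
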